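# Polynomial approximation without boundary regularity: convex bodies and arbitrary compact sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove matching direct and converse theorems for polynomial approximation on every convex body in $\mathbb R^d$, for every order of smoothness, every $0<p\le\infty$ and every $A_\infty$ weight. The constants do not depend on the body. We then prove a Jackson theorem on every compact subset of $\mathbb R^d$, up to a power of $\log n$, and show that some such power is necessary. Finally, we prove that every compact set has optimal polynomial meshes.

## 1. Results

Let $\Pi_n$ be the polynomials of total degree at most $n$, and $E_n(f)$ the distance from $f$ to $\Pi_n$. The basic problem is to describe $E_n(f)$ by the smoothness of $f$.

### Previous results

Matching direct and converse theorems are known for:

- the interval and simple polytopes (Ditzian–Totik [DT]);
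- all convex polytopes (Totik [T1]);
- the sphere and the ball (Dai–Xu [DX]);
- algebraic domains, in the uniform norm (Totik [T2]);
- $C^2$ domains, not necessarily convex (Dai–Prymak [DP1]; the planar case was partly announced by Ivanov [I]).

Ge and Xu [GX] treat the circular cone. Their converse theorem covers only the orders $r=1,2$, and they ask about $r>2$. The problem for general convex bodies is recorded in [Di, §12].

Dubiner [Du] introduced the metrics used below and related $E_n$ to a "modulus of approximation". Our reduction to local approximation in §3 is in the spirit of that work and may overlap with it, but uses no result from it. Dai and Prymak [DP2] proved the doubling property and versions of (2.7) and Lemma 2 below. We give short proofs of these.

### Convex bodies

Let $K\subset\mathbb R^d$ be a convex body, translated so that its centroid is $0$. Let $\mathcal L$ be the set of affine functions $\ell$ with $\ell\ge0$ on $K$ and $\ell(0)=1$. Write $\ell'$ for the linear part of $\ell$. Put
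$$\rho(x,y)=\max_{\ell\in\mathcal L}\big|\sqrt{\ell(x)}-\sqrt{\ell(y)}\big|,\qquad B(x,t)=\{y\in K:\rho(x,y)\le t\},$$
$$D_x=\{v:|\ell'(v)|\le\sqrt{\ell(x)}\ \text{ for all }\ell\in\mathcal L\},\qquad \mathcal D^rg(x)=\max_{v\in D_x}|\partial_v^rg(x)|.$$
On $[-1,1]$ this is the Ditzian–Totik derivative $(1-|x|)^{r/2}|g^{(r)}(x)|$.

Let $w>0$ be integrable, $d\mu=w\,dx$, and $w_B=\mu(B)/|B|$. We assume $w\in A_\infty$: there is a constant $[w]$ with $w_B\le[w]\exp(|B|^{-1}\int_B\log w)$ for all $\rho$-balls $B$. The subscript $p$ refers to $L^p(K,\mu)$ if $p<\infty$, and to unweighted $C(K)$ if $p=\infty$. We write $\|\cdot\|_S$ for the supremum on $S$. Set
$$\Delta^rf[x,y]=\sum_{k=0}^r(-1)^k\binom rkf(x_k),\qquad x_k=x+\tfrac kr(y-x),$$
$$\omega_r(f,t)_p^p=\int_K\frac1{|B(x,t)|}\int_{B(x,t)}|\Delta^rf[x,y]|^p\,\kappa_t(x,y)\,dy\,d\mu(x),$$
where $\kappa_t(x,y)=\min\{1,\ \min_{1\le k\le r}w(x_k)/w_{B(x,t)}\}$. For $w=1$ we have $\kappa_t=1$, and this is a modulus of Ivanov's type. Put $\omega_r(f,t)_\infty=\sup_{\rho(x,y)\le t}|\Delta^rf[x,y]|$.

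**Theorem 1.** *Let $n\ge r\ge1$ be integers, $0<p\le\infty$ and $\theta=\min(p,1)$. The following hold on every convex body, with constants depending only on $d,r,p,[w]$.*

(a) $E_n(f)_p\le C\,\omega_r(f,1/n)_p$.

(b) $\omega_r(f,1/n)_p\le Cn^{-r}\big(\sum_{k=0}^n(k+1)^{r\theta-1}E_k(f)_p^\theta\big)^{1/\theta}$.

(c) $\omega_r(f,1/n)_p\asymp\inf_{g\in\Pi_n}\big(\|f-g\|_p+n^{-r}\|\mathcal D^rg\|_p\big)$. *If $p\ge1$ and $w=1$, the infimum may also be taken over $C^r(\mathbb R^d)$.*

(d) $\|\mathcal D^rP\|_p\le Cn^r\|P\|_p$ *for $P\in\Pi_n$.*

Thus, for $0<\alpha<r$, we have $E_n(f)_p=O(n^{-\alpha})$ if and only if $\omega_r(f,1/n)_p=O(n^{-\alpha})$. This includes the weighted solid cone of [GX], in all orders. For the modulus of [GX] itself, the converse theorem is false when $r>2$ (see §4).

In the uniform norm no metric is needed. Let $\Omega_r(f,t)$ be the supremum of the classical moduli $\omega_r(f\circ\gamma,t)_{C(\mathbb T)}$ over all ellipses $\gamma(\varphi)=c+a\cos\varphi+b\sin\varphi$ contained in $K$. Degenerate ellipses are allowed.

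**Theorem 2.** *For every convex body $K$, every $f\in C(K)$ and all $n,r\ge1$,*
$$E_n(f)_\infty\le C_{d,r}\,\Omega_r(f,1/n),\qquad \Omega_r(f,1/n)\le C_rn^{-r}\sum_{k=0}^n(k+1)^{r-1}E_k(f)_\infty .$$

### Arbitrary compact sets

For compact $K\subset\mathbb R^d$, the Dubiner distance is
$$\mathsf d(x,y)=\sup\{m^{-1}|\arccos P(x)-\arccos P(y)|:\ m\ge1,\ P\in\Pi_m,\ \|P\|_K\le1\}.$$

**Theorem 3.** (a) *Let $K\subset\mathbb R^d$ be any nonempty compact set, $n\ge2$ and $A\ge\log n$. There are finitely many points $z_j\in K$ and polynomials $\psi_j$ of degree at most $m=\lceil C_d\,nA^{17}\rceil$ such that, on $K$,*
$$\psi_j\ge0,\qquad\sum_j\psi_j=1,\qquad\sum_{j:\ \mathsf d(x,z_j)>1/n}\psi_j(x)\le e^{-A}.$$
*Consequently, for every $f\in C(K)$,*
$$E_m(f)_\infty\le\sup_{\mathsf d(x,y)\le1/n}|f(x)-f(y)|+2e^{-A}\|f\|_K .$$

(b) *There is $c>0$ with the following property. For every odd $N\ge5$ there are a compact $K\subset\mathbb R^3$ and a continuous $f:K\to[0,1]$ with $|f(x)-f(y)|\le10N\,\mathsf d(x,y)$, such that $E_m(f)_\infty\ge1/4$ for all $m<cN\sqrt{\log N}$.*

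Let $0<\alpha<1$. Bernstein's dyadic argument shows that $E_n(f)_\infty=O(n^{-\alpha})$ forces $f$ to be $\alpha$-Hölder for $\mathsf d$. By (a), a continuous $\alpha$-Hölder function satisfies $E_n(f)_\infty=O((n^{-1}\log^{17}n)^\alpha)$. So on every compact set the approximation exponent equals the Hölder exponent in this range. By (b), the logarithm cannot be removed from a bound that is uniform in $K$. The best power of the logarithm lies between $1/2$ and $17$, and we do not determine it.

For discretization, no logarithm is needed.

**Theorem 4.** *For every nonempty compact $K\subset\mathbb C^d$ and every $n\ge1$, there is $Y\subset K$ with $\#Y\le2(20n)^d$ such that $\|P\|_K\le2\|P\|_Y$ for all complex polynomials $P$ of degree at most $n$.*

The previous general bound was $O((n\log n)^d)$ [BBCL]. The optimal order was known for special classes. These include convex bodies (Kroó's conjecture, proved in [DP2]), uniformly perfect subsets of $\mathbb R$ [PV], and quasicircles [PPV].

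### Conventions

A *$t$-net* is a maximal subset with pairwise distances greater than $t$. We allow real subscripts in $\Pi_m$. We use the following elementary fact twice; a version with the same proof is in [PV].

**Lemma 1.** *For $\alpha\ne\beta$ in $[0,\pi]$ there is an integer $1\le j\le2\pi/|\alpha-\beta|$ with $|\cos j\alpha-\cos j\beta|>2/3$.*

*Proof.* Put $a=|\alpha-\beta|/2$, $b=(\alpha+\beta)/2$ and $J=\lceil2/\sin a\rceil$. Note that $\sin b\ge\sin a$. Average over $|j|<J$ with the weights $(J-|j|)/J^2$. The average of $\cos2ju$ is $(\sin Ju/(J\sin u))^2\ge0$. Hence
$$(\cos j\alpha-\cos j\beta)^2=(1-\cos2ja)(1-\cos2jb)$$
has average at least $1-\frac14-\frac14$. Finally, $J-1\le\pi/a$. ∎

## 2. Polynomials on a convex body

In §§2–4, constants depend only on $d,r,p,[w]$ and on an exponent $M$, where one appears. The letter $\beta$ denotes exponents independent of $M$, which may change from line to line.

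### Geometry

The set $\mathcal L$ is compact, and $K=\{x:\ell(x)\ge0\text{ for all }\ell\in\mathcal L\}$. Minkowski's inclusion $-K\subset dK$ gives $\ell\le d+1$ on $K$. Hence $\rho\le\sqrt{d+1}$ and $\rho(x,0)\le\sqrt d$. Balls are intersections of $K$ with slabs, so they are convex. The function $\delta(x)=\min_\ell\ell(x)$ is concave.

For $x,y\in K$ and $x(s)=x+s(y-x)$, $0\le s\le1$, we have
$$\rho(x(s),x(s'))\le|s-s'|^{1/2}\rho(x,y),\tag{2.1}$$
$$\sqrt{s(1-s)}\,(y-x)\in\rho(x,y)\,D_{x(s)}.\tag{2.2}$$
To see this, let $a=\sqrt{\ell(x)}$, $b=\sqrt{\ell(y)}$ and $s<s'$. The values of $\ell$ at $x(s)$ and $x(s')$ are $c+(s'-s)a^2$ and $c+(s'-s)b^2$, with $c\ge0$. Since $u\mapsto\sqrt{c+u^2}$ is 1-Lipschitz, (2.1) follows. For (2.2), use $|\ell'(y-x)|=|a-b|(a+b)$ and $s(1-s)(a+b)^2\le(1-s)a^2+sb^2$.

By (2.1), $B(x,\lambda t)\subset x+\lambda^2(B(x,t)-x)$ for $\lambda\ge1$. Therefore
$$|B(x,\lambda t)|\le\lambda^{2d}|B(x,t)|,\qquad\|q\|_{B(x,\lambda t)}\le C\lambda^{2r}\|q\|_{B(x,t)}\quad(q\in\Pi_{r-1}).\tag{2.3}$$
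For $t\le1$ and $c_0=1/(4\sqrt d)$,
$$B(x,t)\text{ contains a ball of radius }c_0t\text{ on which }\delta\ge c_0^2t^2.\tag{2.4}$$
Indeed, take the centre $x'=(1-4c_0^2t^2)x$. Then $\rho(x,x')\le t/2$, and $\sqrt{\ell(x')}\ge2c_0t$ for all $\ell$.

Let $E$ be a subset of a ball $B$, and put $a=|E|/|B|$, $b=\mu(E)/\mu(B)$. Jensen's inequality on $E$ and on $B\setminus E$ gives $-\log[w]\le a\log b+\log2$. That is,
$$\mu(E)/\mu(B)\ge(2[w])^{-|B|/|E|}.\tag{2.5}$$
Together with (2.3), this shows that $\mu$ is doubling.

Write $\Lambda(x,y)=1+n\rho(x,y)$ and $V(x)=\mu(B(x,1/n))$. We use the following standard consequences of doubling:

- A ball of radius $\lambda t$, $\lambda\ge1$, contains at most $C\lambda^\beta$ points of a $t$-net.
- $V(x)\le C\Lambda(x,y)^\beta V(y)$.
- $\int_K\Lambda(x,y)^{-M}d\mu(x)\le CV(y)$ for large $M$.

Next we use inscribed ellipses, a method of Sarantopoulos [S]. For $x\in K$ and $v\in D_x$,
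$$\Phi_{x,v}(u_1,u_2)=\tfrac{1+u_1}2\,x+u_2v\quad\text{maps the closed unit disc into }K.\tag{2.6}$$
This holds because
$$\ell\big(\Phi_{x,v}(\cos2\varphi,\sin2\varphi)\big)=\ell(x)\cos^2\varphi+\sin^2\varphi+2\ell'(v)\sin\varphi\cos\varphi\ge0 .$$
Bernstein's inequality for trigonometric polynomials now gives $|\partial_vP(x)|\le m\|P\|_K$ for $P\in\Pi_m$. Integrating along $[x,y]$ and using (2.2), we get
$$|P(x)-P(y)|\le\pi m\,\rho(x,y)\,\|P\|_K.\tag{2.7}$$

### A partition of unity

**Lemma 2.** *For $x\in K$ and real $m>0$ there is $\phi_{x,m}\in\Pi_m$ with $\phi_{x,m}(x)=1$, $0\le\phi_{x,m}\le1$ on $K$, and $\phi_{x,m}(y)\le C_M(1+m\rho(x,y))^{-M}$ for all $y\in K$ and all $M$.*

*Proof.* Suppose $\rho(x,y)\ge s>0$, and let $\ell$ attain $\rho(x,y)$. On $K$ write $\ell=(d+1)\sin^2(\vartheta/2)$ with $\vartheta\in[0,\pi]$. Then $\cos\vartheta$ is affine and $|\vartheta(x)-\vartheta(y)|\ge cs$. Lemma 1 gives $u=\cos j\vartheta\in\Pi_{C/s}$ with $|u(x)-u(y)|>2/3$. By (2.7), the polynomial $1-(u-u(x))^2/4$ is at most $15/16$ on $B(y,c's)$.

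Boundedly many such balls cover the annulus $\{s\le\rho(x,\cdot)\le2s\}$. The product of the corresponding polynomials is some $Q_s\in\Pi_{C/s}$. It satisfies $Q_s(x)=1$, $0\le Q_s\le1$ on $K$, and $Q_s\le15/16$ on the annulus. If the annulus is empty, $Q_s=1$. Now take
$$\phi_{x,m}=\prod_{i\ge0}Q_{s_i}^{\lceil2^{i/2}\rceil},\qquad s_i=C'2^i/m,$$
with $C'$ so large that the degree is at most $m$. ∎

**Lemma 3.** *Let $m\ge1$, and let $Z\subset K$ be finite, with every point of $K$ within $1/m$ of $Z$. There are $\psi_z\in\Pi_m$, $z\in Z$, with $\sum_z\psi_z=1$ and $0\le\psi_z(x)\le C_M(1+m\rho(x,z))^{-M}$ on $K$, for all $M$.*

*Proof.* Put $m_i=2^{-i-2}m$, and let $I\ge0$ be least with $m_I<1$. Let $Z_i$ be a $1/(2\pi m_i)$-net and $S_i=\sum_{u\in Z_i}\phi_{u,m_i}$. By (2.7) and doubling, $1/2\le S_i\le C_1$ on $K$. Define the polynomials
$$R_i=(1-S_i/C_1)^{i+1},\qquad G_i=(1-R_i)/S_i,\qquad H_i=R_0\cdots R_{i-1}\quad(H_0=1).$$
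On $K$ we have $0\le G_i\le2$ and $0\le H_i\le e^{-ci^2}$. Telescoping gives
$$1=H_I+\sum_{i<I}\sum_{u\in Z_i}H_iG_i\phi_{u,m_i}.$$
Each term has degree at most $\sum_i(i+1)m_i\le m$.

Assign the term $(i,u)$ to a point $z\in Z$ within $1/m$ of $u$. This term is at most $C_M2^{-i}(1+m\rho(\cdot,z))^{-M}$, and each $z$ receives boundedly many terms for each $i$. Assign $H_I$, which is at most $C_Mm^{-M}$, to any point. Let $\psi_z$ be the sum of the terms assigned to $z$. ∎

### Local inequalities

Put
$$P^*_M(x)=\max_{y\in K}|P(y)|\Lambda(x,y)^{-M},\qquad U_x=\{v:|\ell'(v)|\le n^{-1}\sqrt{\ell(x)}+n^{-2}\text{ for all }\ell\in\mathcal L\}.$$
Then $P_M^*(y)\le\Lambda(x,y)^MP^*_M(x)$ and $U_x\subset\Lambda(x,y)U_y$.

**Lemma 4.** *Let $P\in\Pi_n$, $M>0$ and $p<\infty$.*

(i) $|P(y)-P(x)|\le Cn\rho(x,y)P^*_M(x)$ *if $\rho(x,y)\le1/n$.*

(ii) $|\partial_v^rP(x)|\le CP^*_M(x)$ *for $v\in U_x$.*

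(iii) $P_M^*(x)^p\le C\int_{\{\delta\ge c/n^2\}}|P(y)|^p\Lambda(x,y)^{-Mp}V(y)^{-1}d\mu(y)$.

(iv) $\|q\|_B^p\le C\mu(B)^{-1}\int_B|q|^pd\mu$ *for every ball $B$ and every $q\in\Pi_{r-1}$.*

*Proof.* Let $\phi=\phi_{x,n}$, so that $\|P\phi\|_K\le CP^*_M(x)$.

(i) Apply (2.7) to $P\phi$ and to $\phi$ in the identity $P(y)-P(x)=(P\phi)(y)-(P\phi)(x)+P(y)(1-\phi(y))$.

(ii) On the ellipse $\Phi_{x,nv/2}(\cos2\varphi,\sin2\varphi)$, every $\ell$ is at least $\frac34\sin^2\varphi-n^{-1}|\sin\varphi|\ge-n^{-2}$. So this ellipse lies in $(1+n^{-2})K$. For $Q\in\Pi_{2n}$, Chebyshev's growth inequality on rays from $0$ gives $|Q|\le e^4\|Q\|_K$ on that set. Bernstein's inequality then gives $|\partial_vQ(x)|\le4e^4\|Q\|_K$.

Taking $Q=P\phi$ and $Q=\phi$ proves the case $r=1$. Applying that case at every $y\in K$ gives $(\partial_vP)^*_{M+1}(x)\le CP_M^*(x)$. Now iterate.

(iii) Let $y_0$ attain the maximum defining $P^*_M(x)$. Then $P^*_M(y_0)=|P(y_0)|$. By (i), $|P|\ge|P(y_0)|/2$ on $B(y_0,c/n)$. Integrate over the smaller ball given by (2.4).

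(iv) Let $B=B(x,t)$, where we may assume $t\le\sqrt{d+1}$, and take $n=r\lceil1/t\rceil$. Let $y$ maximize $|q|$ on $B(x,t/2)$. By (2.3), both $\|q\|_B$ and $q^*_{2r}(y)$ are at most $C|q(y)|$. By (i), $|q|\ge|q(y)|/2$ on some ball $B(y,ct)\subset B$. ∎

## 3. Proof of Theorem 1

Since $D_x\subset nU_x$, part (d) follows from Lemma 4(ii), (iii) with $M$ large, and Fubini's theorem. For $p=\infty$, (ii) alone suffices.

### Local approximation

We use the theorem of Dekel and Leviatan [DL]: for every convex body $G$ and $0<p\le\infty$, with Lebesgue measure,
$$\inf_{q\in\Pi_{r-1}}\|f-q\|_{L^p(G)}\le C(d,r,p)\sup_h\|\Delta^rf[\cdot,\cdot+h]\|_{L^p(G\cap(G-h))}.\tag{W}$$
For $p<\infty$ it implies
$$\inf_{q\in\Pi_{r-1}}\int_G|f-q|^pdx\le\frac{C(d,r,p)}{|G|}\iint_{G^2}|\Delta^rf[x,y]|^p\,dx\,dy.\tag{3.1}$$
Indeed, for $x\in G\cap(G-h)$ and $y,y'\in G$, the points
$$a_{jk}=(1-\tfrac kr)(x+\tfrac jrh)+\tfrac kr\big(y+\tfrac jr(y'-y)\big),\qquad0\le j,k\le r,$$
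lie in $G$. Interchanging two sums gives
$$\sum_k(-1)^k\tbinom rk\Delta^rf[a_{0k},a_{rk}]=\sum_j(-1)^j\tbinom rj\Delta^rf[a_{j0},a_{jr}].$$
The term $k=0$ is $\Delta^rf[x,x+h]$. By an affine change of variables, the $p$-th power of any other term has integral over $(x,y,y')$ at most $C|G|\iint_{G^2}|\Delta^rf|^p$. Dividing by $|G|^2$ and using (W) proves (3.1).

**Lemma 5.** *Let $p<\infty$ and $B=B(z,1/(2n))$. There is $q\in\Pi_{r-1}$ with $\int_B|f-q|^pd\mu\le CJ$, where*
$$J=|B|^{-1}\iint_{B^2}|\Delta^rf[x,y]|^p\kappa_{1/n}(x,y)\,dy\,d\mu(x).$$

*Proof.* Fix a small $\varepsilon=\varepsilon(d,r,p)$. By (2.5) there is $\eta=\eta(\varepsilon,[w])\in(0,1)$ such that $H=\{x\in B:w(x)<\eta w_B\}$ has $|H|\le\varepsilon|B|$. Call $(x,y)\in B^2$ *good* if $x_1,\dots,x_r\notin H$. For good pairs, $\kappa_{1/n}\ge c\eta$.

Let $q\in\Pi_{r-1}$ minimize $\int_{B\setminus H}|f-q|^pdx$, and let $I$ be the minimum. Put $g=(f-q)\mathbf 1_{B\setminus H}$. Minimality and (3.1) give
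$$I\le C|B|^{-1}\iint_{B^2}|\Delta^rg|^p\,dx\,dy.$$
The pairs with $x_0,\dots,x_r\notin H$ contribute at most $C\eta^{-2}J/w_B$. For the other pairs,
$$|\Delta^rg[x,y]|^p\le C\sum_{j\ne k}|g(x_j)|^p\mathbf 1_H(x_k).$$
The map $(x,y)\mapsto(x_j,x_k)$ has Jacobian at least $r^{-d}$. So these pairs contribute at most $C(d,r,p)\varepsilon I\le I/2$. Hence $w_BI\le CJ$.

For each $x\in B$, the $y$ for which $(x,y)$ is not good form a set of measure at most $r^{d+1}\varepsilon|B|\le|B|/2$. For good pairs,
$$|f(x)-q(x)|^p\le C|\Delta^rf[x,y]|^p+C\sum_{k\ge1}|g(x_k)|^p.$$
Average over the good $y$ and integrate with respect to $d\mu(x)$. The result is at most $CJ+Cw_BI\le CJ$. ∎

### The direct estimate

Write $\omega=\omega_r(f,1/n)_p$, and first let $p<\infty$. Let $t=1/(6n)$, let $Z$ be a $t$-net, and put $B_z=B(z,3t)$. Take $q_z$ from Lemma 5, and set $e_z=\int_{B_z}|f-q_z|^pd\mu$. The balls $B_z$ have bounded overlap, and $B_z\subset B(x,1/n)$ for $x\in B_z$. Hence $\sum_ze_z\le C\omega^p$.

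We claim that, for large $M$,
$$\sum_{z\in Z}\int_K|f-q_z|^p\Lambda(\cdot,z)^{-M}d\mu\le C\omega^p.\tag{3.2}$$
Let $z,z'\in Z$ and $\lambda=1+\rho(z,z')/t$. Divide $[z,z']$ into $\lceil\lambda^2\rceil$ equal parts by points $y_i$. By (2.1), $\rho(y_i,y_{i+1})\le t$. Choose $z_i\in Z$ within $t$ of $y_i$, starting with $z$ and ending with $z'$. Then $B(y_i,t)\subset B_{z_i}\cap B_{z_{i+1}}$. Lemma 4(iv), (2.3) and doubling give
$$\int_{B_{z'}}|q_{z_i}-q_{z_{i+1}}|^pd\mu\le C\lambda^\beta(e_{z_i}+e_{z_{i+1}}).$$
Summing along the chain,
$$\int_{B_{z'}}|f-q_z|^pd\mu\le C\lambda^\beta\sum_{u\in Z\cap B(z,\lambda t)}e_u .$$
Among the pairs $(z,z')$ with $2^j\le\lambda<2^{j+1}$, a given $u$ occurs at most $C2^{j\beta}$ times. Also $\Lambda(\cdot,z)\asymp\lambda$ on $B_{z'}$. Summing over $j$ proves (3.2).

Apply Lemma 3 with $m=n-r+1\ge n/r$, and set $P=\sum_z\psi_zq_z\in\Pi_n$. Since $|f-P|^p\le\sum_z\psi_z^\theta|f-q_z|^p$, (3.2) gives $\|f-P\|_p\le C\omega$. This is (a).

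For $x\in B_z$, Lemma 4(ii) gives
$$n^{-r}\mathcal D^rP(x)=n^{-r}\mathcal D^r(P-q_z)(x)\le C(P-q_z)^*_M(z).$$
By Lemma 4(iii) with $M$ large, and by (3.2),
$$n^{-rp}\|\mathcal D^rP\|_p^p\le C\sum_z\int_K|P-q_z|^p\Lambda(\cdot,z)^{\beta-Mp}d\mu\le C\|f-P\|_p^p+C\omega^p\le C\omega^p.$$

For $p=\infty$, take $q_z$ from (W). The same chain gives $|f(x)-q_z(x)|\le C\Lambda(x,z)^\beta\omega$ on $K$. Both estimates then follow from Lemmas 3 and 4(ii). So, for all $p$, the infimum in (c) is at most $C\omega$.

### The reverse estimate

First, $\omega_r(f,t)_p\le C\|f\|_p$. This is clear for $p=\infty$. For $p<\infty$, the term $k=0$ of the difference contributes at most $\|f\|_p^p$. For $k\ge1$, use $\kappa_t\le w(x_k)/w_{B(x,t)}$ and substitute $x_k$ for $y$. That term contributes at most
$$r^d\int_K\frac1{\mu(B(x,t))}\int_{B(x,t)}|f|^pd\mu\,d\mu(x)\le C\|f\|_p^p.$$

Next let $g\in\Pi_n$, $\rho(x,y)\le1/n$ and $v=y-x$. Then $v\in2U_x$, and
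$$|\Delta^rg[x,y]|\le\|\partial_v^rg\|_{[x,y]}\le C(\partial_v^rg)^*_M(x).$$
Where $\delta(u)\ge c/n^2$ we have $U_u\subset Cn^{-1}D_u$, and hence $|\partial_v^rg(u)|\le Cn^{-r}\Lambda(x,u)^r\mathcal D^rg(u)$. Apply Lemma 4(iii) to $\partial_v^rg$ and integrate. For $p<\infty$ this gives
$$\omega_r(g,1/n)_p\le Cn^{-r}\|\mathcal D^rg\|_p.\tag{3.3}$$

Now let $g\in C^r(\mathbb R^d)$. The Peano kernel of $\Delta^r$ on $[0,1]$ is bounded by $C(s(1-s))^{r-1}$. So (2.2) gives
$$|\Delta^rg[x,y]|\le C\rho(x,y)^r\int_0^1(s(1-s))^{r/2-1}\mathcal D^rg(x(s))\,ds.$$
This proves (3.3) for $p=\infty$. For $w=1$ and $1\le p<\infty$, note that for $F\ge0$ and each $s$,
$$\iint_{\rho(x,y)\le t}F(x(s))\frac{dx\,dy}{|B(x,t)|}\le C\int_KF.$$
To see this, substitute $u=x(s)$ for $x$ if $s\le1/2$, and for $y$ otherwise. The remaining variable lies in $B(u,t)$. Minkowski's integral inequality now gives (3.3) for $g\in C^r$.

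Writing $f=(f-g)+g$ completes the proof of (c).

Finally, let $P_k\in\Pi_k$ be best approximants and $2^j\le n<2^{j+1}$. Telescoping and (d) give
$$\|\mathcal D^rP_{2^j}\|_p^\theta\le CE_0(f)_p^\theta+C\sum_{i=1}^j2^{ir\theta}E_{2^{i-1}}(f)_p^\theta.$$
Taking $g=P_{2^j}$ in (c) proves (b). ∎

## 4. Ellipses and cones

*Proof of Theorem 2.* If $P\in\Pi_k$, then $P\circ\gamma$ is a trigonometric polynomial of degree at most $k$. So the second inequality is the classical converse theorem on the circle.

For the first, write $\Omega(t)=\Omega_r(f,t)$ and $s=r+1$. We have $\Omega(\lambda t)\le(1+\lambda)^r\Omega(t)$. Any two points lie on a degenerate ellipse, so the Jackson–Stechkin theorem gives $E_0(f)_\infty\le C\Omega(1)$. By Theorem 1(a), it is therefore enough to prove $\omega_s(f,t)_\infty\le C\Omega(t)$ for $t\le t_0(d,r)$.

*Step 1: discs.* Let $\Phi$ be an affine map from the unit disc $\mathbb D$ into $K$. Define $F(u_1,u_2,u_3)=f(\Phi(u_1,u_2))$ on the sphere $\mathbb S^2$. The Jackson theorem of [DX] bounds $E_k(F)_\infty$ by a constant times the largest $r$-th difference of $F$ under rotations about coordinate axes through angles at most $1/k$. The orbits of these rotations are mapped to ellipses in $K$, so $E_k(F)_\infty\le C\Omega(1/k)$.

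Symmetrizing in $u_3$ gives $E_k(f\circ\Phi)_{C(\mathbb D)}\le C\Omega(1/k)$. Apply Theorem 1(b) on $\mathbb D$ with order $s$. For small $t$ it gives
$$|\Delta^sf[\Phi u,\Phi u']|\le C\Omega(t)\qquad\text{if }\rho_{\mathbb D}(u,u')\le t.\tag{4.1}$$

*Step 2: interior pairs.* Let $\delta(x)\ge t^2$ and $\rho(x,y)\le t/5$. Put $x^*=x/(1-t^2/2)$ and $v=(y-x)/t$. For all $\ell\in\mathcal L$,
$$\ell(x^*)\ge\ell(x)/2,\qquad|\ell'(v)|\le\tfrac{11}{25}\sqrt{\ell(x)}.$$
So $x^*\in K$ and $v\in D_{x^*}$. The map $\Phi_{x^*,v}$ sends $(1-t^2,0)$ to $x$ and $(1-t^2,t)$ to $y$. These two points of $\mathbb D$ have $\rho_{\mathbb D}$-distance at most $\sqrt2\,t$, because $\xi_2^2\le2(1-|\xi_1|)$ for $|\xi|\le1$. By (2.6) and (4.1), $|\Delta^sf[x,y]|\le C\Omega(t)$.

*Step 3: all pairs.* Fix $z\in K$ and consider the convex body
$$G=B\big(z,(1+\sqrt{sd})t\big)\cap\{\delta\ge t^2\}.$$
An $s$-th difference on a segment is a sum of $N^s$ such differences on subsegments of relative length $1/N$. By (2.1), with $N=N(d,r)$, and Step 2, all $s$-th differences in $G$ are at most $C\Omega(t)$. By (W), $\|f-q\|_G\le C\Omega(t)$ for some $q\in\Pi_{s-1}$.

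Let $x\in B(z,t)$ and $y=(1-st^2)x$. The nodes $(1-kt^2)x$, $1\le k\le s$, lie in $G$. Also $x=\Phi_{x,0}(1,0)$ and $y=\Phi_{x,0}(1-2st^2,0)$, and these preimages are at distance at most $\sqrt{2s}\,t$. So (4.1) gives $|\Delta^sf[x,y]|\le C\Omega(t)$. It follows that $|f-q|\le C\Omega(t)$ on all of $B(z,t)$. Since $z$ is arbitrary, $\omega_s(f,t)_\infty\le C\Omega(t)$. ∎

**The weighted cone.** On $\{(x,t):|x|\le t\le1\}\subset\mathbb R^d$, $d\ge2$, the weight $(t^2-|x|^2)^{\nu-1/2}(1-t)^\gamma$ is in $A_\infty$ for $\nu,\gamma\ge0$. The case $\nu=0$ is the weight of [GX].

To check this, let $h_1,h_2,h_3$ be the functions $t-|x|$, $t$, $1-t$, each divided by its maximum on a ball $B$ of radius $s\le\sqrt{d+1}$. After normalization, the weight is comparable to $(h_1h_2)^{\nu-1/2}h_3^\gamma$. Concavity gives $|B\cap\{h_i<\varepsilon\}|\le d\varepsilon|B|$. So the averages of $|\log h_i|$ and of $h_1^{-3/4}$ over $B$ are bounded.

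Moreover, $|B\cap\{h_2<\varepsilon\}|\le C\varepsilon^d|B|$. Indeed, $\sqrt t$ is Lipschitz for $\rho$, so either $h_2\asymp1$ on $B$, or $t\le Cs^2$ on $B$. In the second case, (2.1) at the apex and doubling give $|B|\ge cs^{2d}$. Hence $h_2^{-3/2}$ also has bounded average. Hölder's inequality with exponents $3/2$ and $3$ finishes the check.

**The question of [GX].** Their modulus uses rotations through the angle $h/\sqrt t$. Take $f(x,t)=x_1$. At the level $t=h^2$, the largest $r$-th rotational difference is $h^2(2\sin\frac12)^r$. But $E_k(f)=0$ for $k\ge1$. So their converse inequality fails in the uniform norm for every $r>2$.

## 5. Proof of Theorem 3(a)

Here $K$ is any compact set, and constants depend only on $d$. Put
$$\mathsf h(x,y)=\max\{q(x)-q(y):q\in\Pi_{7n},\ \|q\|_K\le1\}\le2.$$
This is a continuous metric on $K$. In this section, nets, balls and Lipschitz constants refer to $\mathsf h$. Composing with a Chebyshev polynomial and using Lemma 1, we get
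$$\mathsf d(x,y)>1/n\ \Longrightarrow\ \mathsf h(x,y)>2/3.\tag{5.1}$$

We first build an approximate polynomial partition of unity whose members may be very large but are extremely well localized. We then use it to glue the Taylor expansions of a bounded analytic partition of unity.

### Switches

Let $X\subset K$. A function $g:X\to\mathbb R$ *has $(\varepsilon,m,G)$-switches* if, for every $\tau\in\mathbb R$ and $T\ge1$, there is $P\in\Pi_{mT}$ with
$$|P|\le G\text{ on }X,\qquad|P|\le Ge^{-T}\text{ on }\{g\le\tau\},\qquad|P-1|\le Ge^{-T}\text{ on }\{g\ge\tau+\varepsilon\}.$$
It is essential that $G$ does not depend on $T$. Using $1-P$, we see that $-g$ then has $(\varepsilon,m,G+1)$-switches.

If $q\in\Pi_{7n}$, $\|q\|_K\le1$ and $0<\varepsilon\le1$, then $q$ plus any constant has $(\varepsilon,Cn/\varepsilon,1)$-switches. Indeed, Jackson's theorem gives a polynomial $[-1,1]\to[0,1]$ of degree at most $C/\varepsilon$ that is at most $1/3$ to the left of $\tau$ and at least $2/3$ to the right of $\tau+\varepsilon$. Apply it to $q$, and then apply the polynomial $u\mapsto\mathbb P(\mathrm{Bin}(k,u)>k/2)$ with $k=\lceil18T\rceil$. Hoeffding's inequality gives the required bounds.

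The next lemma adapts the isolation technique of Valiant and Vazirani [VV] and the probabilistic polynomials for OR of [Ta, ABFR].

**Lemma 6.** *Let $L\ge2$ be an integer and $N\le2^L$. Suppose $X$ is covered by $2^L$ balls of radius $\varepsilon$ centred in $X$. Let $g_1,\dots,g_N$ be 1-Lipschitz on $X$ and have $(\varepsilon,m,G)$-switches, with $G\ge1$. Put $G'=(2^{L+1}G)^{25L^3}$. Then for every $\tau$ and every $T\ge1$ there are $\chi_1,\dots,\chi_N\in\Pi_{24L^3mT}$ such that*
$$\sum_i|\chi_i|\le G'\text{ on }X,\qquad|\chi_i|\le G'e^{-T}\text{ on }\{g_i\le\tau\},$$
$$\Big|1-\sum_i\chi_i\Big|\le G'e^{-T}\text{ on }\{\max_ig_i\ge\tau+4L\varepsilon\}.$$
*In particular, $\max_ig_i$ has $(4L\varepsilon,24L^3m,NG')$-switches.*

*Proof.* Put $\tau_a=\tau+3a\varepsilon$ for $0\le a\le L$. For a centre $z$ of the cover, let $I_a(z)=\{i:g_i(z)\ge\tau_a\}$. For $a<L$ and $S\subset\{1,\dots,N\}$, say that $(a,S)$ *isolates* $z$ if $S\cap I_a(z)$ has exactly one element and that element lies in $I_{a+1}(z)$.

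Suppose $I_L(z)\ne\emptyset$. Since $|I_0(z)|\le2^L$, some $a<L$ has $|I_a|\le2|I_{a+1}|$. Choose $b\in\{1,\dots,L+1\}$ with $2|I_a|\le2^b<4|I_a|$. Let $S$ contain each index independently with probability $2^{-b}$. Then $(a,S)$ isolates $z$ with probability
$$|I_{a+1}|\,2^{-b}(1-2^{-b})^{|I_a|-1}\ge1/16.$$

Draw $16L$ independent sets for each $b$, and pair each set with every $a<L$. A given $z$ with $I_L(z)\ne\emptyset$ is isolated by no pair with probability at most $e^{-L}<2^{-L}$. So there is a list $(a_\nu,S_\nu)$ of at most $24L^3$ pairs such that every such $z$ is isolated by one of them.

Let $P_{i,a}$ be the switch for $g_i$ with threshold $\tau_a+\varepsilon$ and parameter $T$. Put
$$R_\nu=1-\sum_{i\in S_\nu}P_{i,a_\nu},\qquad\chi_i=\sum_{\nu:\ i\in S_\nu}R_1\cdots R_{\nu-1}P_{i,a_\nu}.$$
Then $1-\sum_i\chi_i=\prod_\nu R_\nu$, and $|R_\nu|\le2^{L+1}G$ on $X$. The degree bound and the first two estimates follow at once.

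Suppose $\max_ig_i(x)\ge\tau+4L\varepsilon$, and let $z$ be a centre within $\varepsilon$ of $x$. Then $I_L(z)\ne\emptyset$, so some $(a_\nu,S_\nu)$ isolates $z$. One index $i\in S_\nu$ has $g_i(x)\ge\tau_{a_\nu}+2\varepsilon$, and all the others have $g_i(x)\le\tau_{a_\nu}+\varepsilon$. Hence $|R_\nu(x)|\le NGe^{-T}$, which gives the third estimate. ∎

### Distance functions and the size of nets

Let $z_1,\dots,z_N$ be an $\varepsilon$-net of $X$, with $N\le2^L$. Choose $q_{ij}\in\Pi_{7n}$ with $\|q_{ij}\|_K\le1$ and $q_{ij}(z_i)-q_{ij}(z_j)=\mathsf h(z_i,z_j)$. Put
$$u_{ij}=q_{ij}-q_{ij}(z_j),\qquad h_j=\max_iu_{ij}.$$
Each $h_j$ is 1-Lipschitz, and on $X$
$$\mathsf h(x,z_j)-2\varepsilon\le h_j(x)\le\mathsf h(x,z_j),\tag{5.2}$$
with equality on the right at the net points. By Lemma 6,
$$\pm h_j\text{ have }\big(4L\varepsilon,\ CL^3n/\varepsilon,\ e^{CL^4}\big)\text{-switches on }X.\tag{5.3}$$

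We deduce that every $\varepsilon$-net $Z$ of $K$, with $\varepsilon\le1$, has
$$N=\#Z\le C(n/\varepsilon)^{2d}.\tag{5.4}$$
The set $Z$ is finite by compactness. Apply (5.3) to $X=Z$, with $L=\lceil\log_2N\rceil+2$ and with $\varepsilon/(4L)$ in place of $\varepsilon$. Take $\tau=0$ and $T=CL^4$. We obtain $N$ polynomials $1-P_j$ of degree at most $CL^8n/\varepsilon$ whose matrix of values on $Z$ is entrywise within $1/(2N)$ of the identity. They are linearly independent, so $N\le(CL^8n/\varepsilon)^d$. Since $L^{8d}\le C\sqrt N$, (5.4) follows.

### The two partitions of unity

Now fix
$$X=K,\qquad L=\lceil C_0A\rceil,\qquad k=6L,\qquad\varepsilon=1/(204L^3),$$
and an $\varepsilon$-net $z_1,\dots,z_N$ of $K$. If $C_0=C_0(d)$ is large, then (5.4) and $A\ge\log n$ give $N\le2^L$.

By (5.3), we may apply Lemma 6 to $g_j=-h_j$, with $4L\varepsilon$ in place of $\varepsilon$. Take $\tau=-(1+16L^2)\varepsilon$. Note that $\max_jg_j\ge-\varepsilon$ on all of $K$, and that $17L^2\varepsilon=1/(2k)$. Using (5.2), we get for each $T\ge1$ polynomials $\chi_j$ of degree at most $CL^9nT$ such that, on $K$, with $G=e^{CL^7}$,
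$$\sum_j|\chi_j|\le G,\qquad\Big|1-\sum_j\chi_j\Big|\le Ge^{-T},\qquad|\chi_j(x)|\le Ge^{-T}\ \text{ if }\mathsf h(x,z_j)\ge\tfrac1{2k}.\tag{5.5}$$

For $\zeta\in\mathbb C^{N\times N}$ define
$$W_l(\zeta)=\Big(\sum_ie^{k\zeta_{il}}\Big)^{-1},\qquad F_l=W_l\Big/\sum_jW_j.$$
On the tube $\|\operatorname{Im}\zeta\|_\infty<1/k$, all the exponentials lie in the sector $|\arg|<1$. Hence so do all the $W_l$. Therefore $F_l$ is holomorphic on the tube, and $|F_l|\le1/\cos1\le2$ there.

Let $u(x)=(u_{ij}(x))_{i,j}$ and $\sigma_l(x)=F_l(u(x))$. These functions are positive and sum to $1$. We have $N^{-1}e^{-kh_l}\le W_l(u)\le e^{-kh_l}$. So (5.1) and (5.2) give
$$\sigma_l(x)\le Ne^{-k(2/3-3\varepsilon)}\le Ne^{-3L}\qquad\text{if }\mathsf d(x,z_l)>1/n.\tag{5.6}$$

### Gluing

Let $Q_{lj}(x)$ be the Taylor polynomial of degree $s$ of $F_l$ at $u(z_j)$, evaluated at $u(x)$. Then $Q_{lj}\in\Pi_{7ns}$. We have $\|u(x)-u(z_j)\|_\infty\le\mathsf h(x,z_j)$. By Cauchy's estimate on a complex line, the homogeneous term of degree $i$ has modulus at most $2(k\,\mathsf h(x,z_j))^i$. Hence
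$$|\sigma_l-Q_{lj}|\le2^{1-s}\ \text{ where }\mathsf h(\cdot,z_j)\le\tfrac1{2k},\qquad|\sigma_l-Q_{lj}|\le5(2k)^s\ \text{ on }K.$$
Put $\tilde\psi_l=\sum_j\chi_jQ_{lj}$. By (5.5),
$$\|\sigma_l-\tilde\psi_l\|_K\le G\big(e^{-T}+2^{1-s}+5N(2k)^se^{-T}\big).$$
Choose first $s=\lceil C'L^7\rceil$ and then $T=C''L^8$, so that the right side is at most $\eta=e^{-3L}$. Then $\deg\tilde\psi_l\le CnL^{17}$.

Finally, set
$$\psi_l=\frac{\tilde\psi_l+2\eta+N^{-1}(1-\sum_j\tilde\psi_j)}{1+2N\eta}.$$
Then $\sum_l\psi_l=1$, and $0\le\psi_l\le\sigma_l+4\eta$ on $K$. By (5.6), the sum of $\psi_l(x)$ over those $l$ with $\mathsf d(x,z_l)>1/n$ is at most $5N^2e^{-3L}\le e^{-A}$. The polynomial $\sum_lf(z_l)\psi_l$ gives the bound for $E_m(f)_\infty$. ∎

## 6. Proof of Theorem 3(b)

Let $D=\lfloor\log_2N\rfloor$ and $h=1/(ND)$. We place a binary tree of depth $D$ in $\mathbb R^3$. The root is at $0$. A non-leaf node $x_v$ carries a line $\Gamma_v=x_v+\mathbb Re_v$, with $|e_v|=1$, and its children are $x_v\pm he_v$.

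Choose the directions one at a time, parents before children. Require $\Gamma_v$ to differ from its parent's line and to be skew to every other earlier line. This is possible because, inductively, $x_v$ lies on no earlier line except its parent's. There are fewer than $N$ lines, and all nodes satisfy $|x_v|\le1/N$. Let $K$ be the part of the union of the lines in the closed unit ball.

*Each leaf is far from the root.* Fix a leaf $y$. Define a continuous function $u$ on the union of the lines, with $u(0)=0$, as follows. On the $D$ lines of the path from $0$ to $y$, it is affine and increases along the path with slope $N$. On every other line it is constant. Then $u(y)=1$ and $|u(x)|\le2+N|x|$.

The function $u$ is the restriction of a polynomial in $\Pi_N$. To see this, suppose $Q\in\Pi_J$ agrees with $u$ on the first $J\ge1$ lines, and let $\Gamma_v$ be the next line. The affine functions vanishing on a line skew to $\Gamma_v$ restrict to all affine functions on $\Gamma_v$. Those vanishing on the parent line restrict to all affine functions vanishing at $x_v$. Taking sums of products, with one factor for each earlier line, we find a polynomial in $\Pi_J$ that vanishes on the first $J$ lines and equals $u-Q$ on $\Gamma_v$. This completes the induction.

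Let $T_N$ be the Chebyshev polynomial. Since $N$ is odd, $\phi(x)=T_N(|x|)/(N|x|)$ is a polynomial. On the unit ball,
$$|\phi(x)|=\frac{|\sin(N\arcsin|x|)|}{N|x|}\le\min\Big(1,\frac1{N|x|}\Big),$$
and $|\phi(x)|\ge2/\pi$ for $|x|\le1/N$. So $u\phi/3\in\Pi_{2N}$ is bounded by $1$ on $K$, vanishes at $0$, and has modulus greater than $1/5$ at $y$. Hence $\mathsf d(0,y)\ge1/(10N)$.

Put $f=\min(1,10N\,\mathsf d(0,\cdot))$. It is continuous, because on each segment of $K$ the distance $\mathsf d$ is at most the Dubiner distance of that segment. It vanishes at $0$ and equals $1$ at every leaf.

*The leaves cannot all be separated from the root at once.* Suppose $P\in\Pi_m$ and $\|f-P\|_K\le1/4$. Bernstein's inequality on the segment $x_v+[-\frac12,\frac12]e_v\subset K$ gives
$$\big|\tfrac12P(x_v+he_v)+\tfrac12P(x_v-he_v)-P(x_v)\big|\le Cm^2h^2.$$
So the mean of $P$ over the leaves differs from $P(0)$ by at most $CDm^2h^2=Cm^2/(N^2D)$. This difference is at least $1/2$. Hence $m\ge cN\sqrt D$. ∎

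## 7. Proof of Theorem 4

In this section polynomials are complex. For $Y\subset K$ put $H_Y(k)=\dim\Pi_k|_Y$, and let $m=6dn$.

*An upper bound for the growth of $H_Y$.* We use Macaulay's standard monomials. Order the monomials by degree and then lexicographically. Call a monomial standard if it is not a linear combination of smaller ones on $Y$. Divisors of standard monomials are standard, and $H_Y(k)$ counts the standard monomials of degree at most $k$.

Let $\mathcal S_k\subset\mathbb N_0^{d+1}$ be the set of their exponents, homogenized to degree $k$. If $\beta\in\mathcal S_{k+1}$ and $\beta_i>0$, then $\beta-e_i\in\mathcal S_k$. Hence
$$(k+1)H_Y(k+1)=\sum_{\beta\in\mathcal S_{k+1}}\sum_i\beta_i\le\sum_{\alpha\in\mathcal S_k}\sum_i(\alpha_i+1)=(k+1+d)H_Y(k).$$
So, for every nonempty $Y$,
$$H_Y(m+n)\le e^{1/6}H_Y(m)<\tfrac{19}{16}H_Y(m).\tag{7.1}$$

*A greedy sequence.* Suppose the theorem fails. Since $\binom{m+d}d\le(20n)^d$, we can choose successively $2\binom{m+d}d$ points $x_j\in K$ and polynomials $P_j\in\Pi_n$ with
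$$P_j(x_j)=1=\|P_j\|_K,\qquad|P_j(x_i)|\le\tfrac12\quad(i<j).$$
Let $Y$ be a minimal nonempty set of these points with $\#Y\ge2H_Y(m)$. Keep the inherited order, and put $H=H_Y(m)$. By minimality, $\#Y=2H$, and $\#Y'\le2H_{Y'}(m)$ for all $Y'\subset Y$.

Let $v_j\in\mathbb C^H$ list the values at $x_j\in Y$ of a basis of $\Pi_m|_Y$. The Rado–Horn theorem [H] says that a finite family of vectors splits into two linearly independent families if every subfamily has at most twice as many members as its rank. So the $v_j$ split into two bases, indexed by $I_1$ and $I_2$.

*Balancing.* We use a scaling argument in the manner of Forster [F]. For $s\in\mathbb R^Y$ let
$$\Psi(s)=\log\det\sum_je^{s_j}v_jv_j^*-\tfrac12\sum_js_j.$$
By the Cauchy–Binet formula, the determinant is at least
$$c\big(e^{\sum_{I_1}s_j}+e^{\sum_{I_2}s_j}\big)\ge2c\,e^{\frac12\sum_js_j},$$
with $c>0$ independent of $s$. Thus $\Psi$ is smooth and bounded below, so its gradient takes arbitrarily small values.

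Let $A$ and $A'$ be the orthogonal projections of $\mathbb C^Y$ onto the spaces of vectors $(e^{s_j/2}P(x_j))_j$ with $P\in\Pi_m$ and $P\in\Pi_{m+n}$, respectively. Then $\partial_j\Psi=A_{jj}-\frac12$. So we may choose $s$ with all $A_{jj}$ arbitrarily close to $\frac12$.

*A lower bound for the growth of $H_Y$.* Put $b_j=\sum_{i<j}|A_{ij}|^2$. The vector $u=(P_j(x_i)A_{ij})_i$ lies in the range of $A'$, so $|u_j|^2\le A'_{jj}\|u\|^2$. We have $u_j=A_{jj}$. Since $\sum_i|A_{ij}|^2=A_{jj}$, we also have $\|u\|^2\le A_{jj}-\frac34b_j$. Therefore
$$A'_{jj}\ge\frac{A_{jj}^2}{A_{jj}-\frac34b_j}\ge A_{jj}+\tfrac34b_j.$$
As $A$ is Hermitian, $\sum_jb_j=\frac12\sum_j(A_{jj}-A_{jj}^2)$, and this is arbitrarily close to $H/4$. Summing over $j$ gives $H_Y(m+n)\ge\frac{19}{16}H$, which contradicts (7.1). ∎

## References

[ABFR] J. Aspnes, R. Beigel, M. Furst, S. Rudich, The expressive power of voting polynomials, *Combinatorica* 14 (1994).

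[BBCL] T. Bloom, L. Bos, J.-P. Calvi, N. Levenberg, Polynomial interpolation and approximation in $\mathbb C^d$, *Ann. Polon. Math.* 106 (2012).

[Di] Z. Ditzian, Polynomial approximation and $\omega^r_\varphi(f,t)$ twenty years later, *Surv. Approx. Theory* 3 (2007).

[DL] S. Dekel, D. Leviatan, Whitney estimates for convex domains with applications to multivariate piecewise polynomial approximation, *Found. Comput. Math.* 4 (2004).

[DP1] F. Dai, A. Prymak, Polynomial approximation on $C^2$-domains, arXiv:1910.11719 and arXiv:2206.01544.

[DP2] F. Dai, A. Prymak, Optimal polynomial meshes exist on any multivariate convex domain, *Found. Comput. Math.* 24 (2024).

[DT] Z. Ditzian, V. Totik, *Moduli of Smoothness*, Springer, 1987.

[Du] M. Dubiner, The theory of multi-dimensional polynomial approximation, *J. Anal. Math.* 67 (1995).

[DX] F. Dai, Y. Xu, Moduli of smoothness and approximation on the unit sphere and the unit ball, *Adv. Math.* 224 (2010).

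[F] J. Forster, A linear lower bound on the unbounded error probabilistic communication complexity, *J. Comput. System Sci.* 65 (2002).

[GX] Y. Ge, Y. Xu, Best approximation by polynomials on the conic domains, arXiv preprint, June 2025.

[H] A. Horn, A characterization of unions of linearly independent sets, *J. London Math. Soc.* 30 (1955).

[I] K. G. Ivanov, Approximation of functions of two variables by algebraic polynomials I, in *Anniversary Volume on Approximation Theory and Functional Analysis*, Birkhäuser, 1984.

[PPV] D. Pinasco, J. P. Pinasco, M. V. Venuti, Optimal polynomial meshes on quasicircles via conformal scale comparison, arXiv:2611.32577.

[PV] D. Pinasco, M. V. Venuti, Optimal polynomial meshes beyond geometric boundary regularity via Green sublevels, arXiv:2608.27618.

[S] Y. Sarantopoulos, Bounds on the derivatives of polynomials on Banach spaces, *Math. Proc. Cambridge Philos. Soc.* 110 (1991).

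[T1] V. Totik, Polynomial approximation on polytopes, *Mem. Amer. Math. Soc.* 232 (2014), no. 1091.

[T2] V. Totik, Polynomial approximation in several variables, *J. Approx. Theory* 252 (2020).

[Ta] J. Tarui, Probabilistic polynomials, $AC^0$ functions and the polynomial-time hierarchy, *Theoret. Comput. Sci.* 113 (1993).

[VV] L. Valiant, V. Vazirani, NP is as easy as detecting unique solutions, *Theoret. Comput. Sci.* 47 (1986).
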